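\documentclass{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}

\newtheorem{teo}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\numberwithin{equation}{subsection}

\newcommand{\mQ}{{\mathbb Q}}
\newcommand{\mZ}{{\mathbb Z}}
\newcommand{\mW}{{\mathbb W}}
\newcommand{\bB}{{\bf B}}
\newcommand{\bU}{{\bf U}}
\newcommand{\rW}{{\rm W}}
\newcommand{\rR}{{\rm R}}
\newcommand{\rH}{{\rm H}}
\newcommand{\rN}{{\rm N}}
\newcommand{\RG}{{\rm R}\Gamma}
\newcommand{\AS}{{\rm AS}}
\newcommand{\Log}{{\rm Log}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Ind}{{\rm Ind}}
\newcommand{\Spd}{{\rm Spd}}
\newcommand{\Spa}{{\rm Spa}}
\newcommand{\sw}{{\rm sw}}
\newcommand{\lng}{{\rm length}}
\newcommand{\dimtot}{{\rm dimtot}}
\newcommand{\cA}{{\mathscr A}}
\newcommand{\cF}{{\mathscr F}}
\newcommand{\cH}{{\mathscr H}}
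\newcommand{\cK}{{\mathscr K}}
\newcommand{\cL}{{\mathscr L}}
\newcommand{\cY}{{\mathscr Y}}
\newcommand{\co}{{\mathscr O}}
\newcommand{\fF}{{\mathfrak F}}
\newcommand{\fn}{{\mathfrak n}}

\begin{document}

\title{Local Fourier inversion in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Laumon's local Fourier transform is an exact and fully faithful functor on the $\ell$-adic Galois representations of a local field of equal characteristic $p$, and its rank is the sum of the dimension and the Swan conductor. We define a local Fourier transform for every complete discrete valuation field of mixed characteristic with perfect residue field, with values in the Galois representations of a field of Laurent series, and we prove an inversion formula for it. The three properties above then hold in mixed characteristic, with no condition on $p$ or on the ramification.
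\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $k$ be a perfect field of characteristic $p$. The local Fourier transform of Laumon sends an $\ell$-adic Galois representation $V$ of $k((x))$ to one of $k((z))$. It is exact, it has rank $\sw(V)+\dim(V)$, and it can be inverted, so that it is fully faithful (\cite{laumon} 2.4.3). The last property makes it a tool for studying irreducible representations, as in Henniart's proof of the numerical local Langlands correspondence \cite{henniart}. Abbes and Saito \cite{as2} computed it on a large class of monomial representations. This theory rests on the Artin--Schreier sheaf of the function $x/z$, which has no meaning when $x$ is a uniformizer of a $p$-adic field. In this article, we replace that sheaf by one which exists in mixed characteristic, and we prove that the resulting transform can be inverted.

\subsection{}
Let $K$ be a complete discrete valuation field of characteristic $0$ with residue field $k$. Let $\kappa$ be the perfection of $k(u_0,u_1,\dots)$, and put $F=\kappa((z))$. The $u_i$ should be thought of as the coordinates of a generic additive character of $K$ of fixed conductor. We define a functor $\fF$ from $\ell$-adic representations of the absolute Galois group $G_K$ to those of $G_F$. Our main theorems (\ref{rank} and \ref{full}) say that $\fF$ is exact and that
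\begin{eqnarray}
\dim \fF(V)&=&\sw(V)+\dim(V),\label{introa}\\
\Hom_{G_F}(\fF(V),\fF(W))&=&\Hom_{G_K}(V,W).\label{introb}
\end{eqnarray}
Thus an irreducible representation $V$ of $G_K$, however wild, has an irreducible transform of dimension $\sw(V)+\dim(V)$, and this transform determines $V$. The same holds with torsion coefficients.

\subsection{}
The definition is geometric. Let $C$ be a completed algebraic closure of $F$. In equal characteristic, the Milnor fiber that underlies Laumon's vanishing cycles is the open unit disc over $C$. We replace the punctured disc by the Fargues--Fontaine space $Y_C$ of untilts of $C$ over $K$, on which $V$ defines a local system. Assume, in this introduction only, that $K$ is absolutely unramified. A point of $Y_C$ is then cut out by a Witt vector $\xi$ close to $p$, unique up to a unit close to $1$. The operator $(1-\varphi/p)\log$ is integral on such units. Therefore the Artin--Schreier--Witt sheaf $\cL$ of the polar part of
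\begin{equation}
[z^{-1}]\cdot u\cdot\Big(1-\frac{\varphi}{p}\Big)\log\frac{\xi}{p},\qquad u=\sum_{i\geq 0}[u_i]p^i,
\end{equation}
does not depend on the choice of $\xi$. We put $\fF(V)=\rH^1_c(Y_C,V\otimes\cL)$.

\subsection{}
The inversion formula (\ref{inv}) is a statement about ramification. Suppose that $W$ has a single slope $s>0$. Then the inverse transform of $\fF(W)$ is supported at one point of $Y$, the Gauss point of radius $|z|^{1/(1+s)}$, and its lowest cohomology there is $W$. The Galois group of this point maps onto the inertia group of $K$, and \eqref{introb} follows.

The proof has two steps. We first integrate over $u$. This confines the convolution of $\cL$ and $\cL^{-1}$ to the tube of radius $|z|$ around the diagonal of $Y\times Y$. We then study $W$ on the fibers of this tube, which are discs. Depending on the position of the disc, $W$ is constant on it, or has no cohomology on slightly smaller discs, or is a sum of linear Artin--Schreier sheaves. Only the last case contributes. This second step transposes to $Y$ an idea of Abbes and Saito, who read ramification on tubular neighborhoods \cite{as1} and on dilatations of the diagonal \cite{as2}; see also \cite{deligne2}.

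\subsection{}
The result falls short of Laumon's in two respects. We do not describe the essential image of $\fF$. Moreover, the first step above uses all the variables $u_i$, and we do not claim that the transform remains fully faithful when they are specialized to elements of $k$. Determinants are not studied here.

\subsection{}
Section \ref{witt} constructs the logarithm needed for an arbitrary field $K$. In \S\ref{lft} we define the transform and state the theorems. Section \ref{discs} studies Galois representations on the discs of $Y$, and \S\ref{proofs} proves the inversion formula and full faithfulness. Formula \eqref{introa} is proved in the appendix.

\subsection{}
Two other Fourier transforms occur in $p$-adic geometry. That of Ramero \cite{ramero} concerns sheaves on the analytic affine line. That of Ansch\"utz and Le Bras \cite{alb} concerns Banach--Colmez spaces. It applies to a representation of $G_K$ through its restriction to a Lubin--Tate tower, on which every character becomes unramified, so its rank is not given by \eqref{introa}. The operator $(1-\varphi/p)\log$ is classical in the theory of the Artin--Hasse exponential and of explicit reciprocity laws, and we use its extension by Honda \cite{honda}. The appendix follows Deligne's method of symmetric powers \cite{deligne1}. Symmetric powers of the Fargues--Fontaine curve were applied to class field theory by Fargues \cite{fargues}.

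\section*{Notation and conventions}

\subsection{}
We fix a prime $p$ (possibly $2$), a perfect field $k$ of characteristic $p$, a totally ramified extension $K$ of $K_0=\rW(k)[1/p]$ of finite degree $e$, and a uniformizer $\pi$ of $K$. We fix a prime $\ell\neq p$, a finite extension $E$ of $\rW(\overline{\mathbb F}_\ell)[1/\ell]$ with valuation ring $\co$, and an injective character $\psi\colon\mQ_p/\mZ_p\to\co^\times$. The letter $\Lambda$ denotes an Artinian quotient of $\co$.

Unless otherwise stated, a {\em representation} is a $\Lambda$-module of finite length with a smooth action. We write $G^r$ for the upper ramification groups. A representation of $G_K$ has a slope decomposition $V=\bigoplus_{s\geq0}V^{(s)}$. Here $V^{(0)}$ is tame, and for $s>0$ the group $G_K^{s+}$ acts trivially on $V^{(s)}$ while $G_K^s$ has no invariants. We put
\[
\dimtot(V)=\sum_s(1+s)\,\lng(V^{(s)})=\sw(V)+\lng(V).
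\]

\subsection{}\label{coh}
We use the \'etale cohomology of diamonds \cite{scholze}. All our complexes are bounded below and overconvergent (\cite{fs} IV.2), so rings of integral elements play no role. We therefore describe a space by its points with values in perfectoid algebras $R$ over $k((z^{1/p^\infty}))$. These carry the spectral norm, with $|z|<1$ fixed. A {\em geometric point} has values in a complete algebraically closed field $C'$. A space is called {\em compact} if it is a spatial diamond. A closed subset of the Berkovich space of a compact space defines a compact subspace. We use the following standard facts.

(a) Direct images under quasi-compact quasi-separated maps commute with base change, and cohomology commutes with cofiltered limits of compact spaces (\cite{scholze} 17.6 and 14.9). In particular, pull-back along a map of compact spaces with acyclic geometric fibers preserves cohomology.

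(b) Assume $k$ algebraically closed. Let $X$ be an affine $k$-variety, $\cF$ be a constructible sheaf on $X$, and $X^\circ$ be the space $R\mapsto X(R^\circ)$ over $C'$. Then $\RG(X^\circ,\cF)=\RG(X,\cF)$, by (\cite{huber} 3.5.13) and the local acyclicity of constant families. In particular, closed polydiscs of finite or countable dimension are acyclic, and the Artin--Schreier sheaf of $ct$, for $c\neq0$, has no cohomology on the disc $|t|\leq|c|^{-1}$.

(c) Let $h$ be a continuous real function on a compact space $X$. If a sheaf $\cF$ has no cohomology on $h^{-1}(I)$ for every closed interval $I\subset\,]r,\infty[$, then $\RG(X,\cF)=\RG(\{h\leq r\},\cF)$. This follows from the Mayer--Vietoris sequence and (a).

\begin{lem}\label{homotopy}
Let $f,g\colon Z\to X$ be two maps of compact spaces with a common section, and $\cF$ be a sheaf on $X$. If $g^*\cF$ has no cohomology on the geometric fibers of $f$, then $\RG(X,\cF)=0$.
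\end{lem}

Indeed, the identity of $\RG(X,\cF)$ factors through $\RG(Z,g^*\cF)=\RG(X,\rR f_*g^*\cF)$, which vanishes by \ref{coh}(a).

\section{A logarithm on Witt vectors}\label{witt}

\subsection{}\label{norm}
For a perfect $k$-algebra $A$, we put $\mW(A)=\rW(A)\otimes_{\rW(k)}\co_K$. Let $R$ be a perfectoid algebra. For $w=\sum[w_i]\pi^i\in\mW(R)[1/p]$, we put $\|w\|=\sup_i|w_i|$. This is the infimum of the $|z^r|$, $r\in\mZ[1/p]$, such that $w\in[z^r]\mW(R^\circ)[1/p]$. Hence $\|\cdot\|$ is ultrametric and submultiplicative, and it is trivial on $K$. It is also the maximum of the norms of the coordinates in a $\rW(k)$-basis of $\co_K$. The Frobenius $\varphi$ of $\rW(R)[1/p]$ raises norms to the power $p$.

Let $J(R)$ be the ideal of elements of $\mW(R^\circ)$ of norm $<1$. Then $1+J(R)$ is a group, and
\begin{equation}\label{norma}
\|\xi v\|=\|v\|\qquad(\xi\in\pi^d+J(R),\ v\in\mW(R^\circ)).
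\end{equation}
Let $\bB(R)$ be the quotient of $\mW(R^\circ)[1/p]$ by the elements of norm $<|z|$. It is a $K$-algebra, and the elements of norm $<1$ form a nil ideal $\fn(R)$. So $\log\colon1+\fn(R)\to\fn(R)$ is given by a finite sum on each element.

\begin{prop}\label{log}
There is a homomorphism $\Log\colon1+\fn(R)\to\fn(R)$, functorial in $R$, with the following properties.

{\rm (i)} If $\|v\|<1$, then $\Log(1+v)-v$ is the class of an element of norm $\leq\|v\|^2$.

{\rm (ii)} If $v\in J(R)$, then $\Log(1+v)$ is the class of an element of $\mW(R^\circ)$.
\end{prop}

Fix a $\rW(k)$-basis of $\co_K$. The series $f(X)=\log(1+X)$, written in this basis, is the logarithm of a commutative formal group of dimension $e$ over $\rW(k)$. By Honda's theorem (\cite{honda} Theorem~4), there are matrices $C_j\in{\rm M}_e(\rW(k))$ such that
\begin{equation}\label{honda}
f(X)+\frac1p\sum_{j\geq1}C_j\,f^{\varphi^j}(X^{p^j})\in\rW(k)[[X]]^e.
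\end{equation}
Here $\varphi^j$ acts on the coefficients, and $X^{p^j}$ is taken coordinatewise. We let $\varphi$ act on $\bB(R)$ through the coordinates, and we put
\[
\Log(1+v)=f(v)+\frac1p\sum_{j\geq1}C_j\,\varphi^j(f(v)).
\]
The sum is finite, $\Log$ is a homomorphism, and (i) is clear.

Let $v\in J(R)$. Coordinatewise, we have $\varphi^j(v)=v^{p^j}+pv'$, with $v'$ integral and of norm $<1$. The series $f^{\varphi^j}$ is $\log(1+X)$ for the twist of the algebra $\co_K$ by $\varphi^j$. Computing in this twist, we get
\[
\varphi^j(f(v))-f^{\varphi^j}(v^{p^j})=\log\big(1+pv'(1+v^{p^j})^{-1}\big).
\]
This is $p$ times an integral element, since $p^{n-1}/n\in\mZ_p$ for all $n\geq1$. So (ii) follows from \eqref{honda}.

We fix the basis and the $C_j$ from now on. If $K=K_0$, we may take $\Log=(1-\varphi/p)\log$.

\subsection{}\label{asw}
Let $\overline{\rW}$ be the v-sheaf associated to the quotient of $\rW(R)[1/p]$ by $\rW(R)$ and by the elements of norm $<1$. Since $\varphi-1$ is bijective on each $\rW_n(R^{\circ\circ})$, the map $\varphi-1\colon\overline{\rW}\to\overline{\rW}$ is surjective with kernel $\mQ_p/\mZ_p$. Through $\psi$, a section $w$ of $\overline{\rW}$ defines a local system $\cA(w)$ of rank one, additively in $w$. We write $\AS(t)=\cA([t]/p)$ for the Artin--Schreier sheaf of $t$.

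Choose a generator $\vartheta$ of the inverse different of $K/K_0$, and put $\tau(w)=\Tr_{K/K_0}(\vartheta w)$. Then $\tau$ maps $\mW(R)$ to $\rW(R)$, and we normalize $\vartheta$ so that $\tau([t]/\pi)\equiv[t]/p$ modulo $\rW(R)$. Given $u=\sum[u_i]\pi^i\in\mW(R^\circ)^\times$, we put
\begin{equation}
\lambda(v)=\tau\big([z^{-1}]\,u\,\Log(v)\big)\in\overline{\rW}(R)\qquad(v\in1+\fn(R)).
\end{equation}
By \ref{log}(ii), $\lambda$ is a homomorphism that vanishes on $1+J(R)$.

\subsection{}\label{ext}
Let $L/K$ be a totally ramified finite extension, with uniformizer $\pi_L$ and different $(\pi_L^m)$. We mark by a subscript $L$ the objects of \ref{norm} relative to $L$, and we put $\tau_L=\tau\circ\Tr_{L/K}$ and $\lambda_L=\lambda\circ\rN_{L/K}$. Then $\lambda_L$ vanishes on $1+J_L$. The map $\tau_L$ is integral on $\pi_L^{-m}\mW_L$, and $\tau_L([t]\pi_L^{-m-1})\equiv[\gamma t]/p$ for some $\gamma\in k^\times$. If $\xi\in\pi_L^d+J_L$ and $\|\delta\|\leq|z|$, we have
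\begin{equation}\label{lin}
\lambda_L\big((\xi+\delta)/\pi_L^d\big)=\lambda_L\big(\xi/\pi_L^d\big)+\tau_L\big([z^{-1}]\,u\,\delta\,\pi_L^{-d}\big).
\end{equation}
Indeed, $\delta\fn_L=0$ in $\bB_L$. So $(\xi+\delta)/\xi=1+\delta\pi_L^{-d}$, its norm is $1+\Tr_{L/K}(\delta\pi_L^{-d})$, and \ref{log}(i) applies.

\section{The local Fourier transform}\label{lft}

\subsection{}
We put $\cY=\Spd(\co_K)$ and $Y=\Spd(K)$, and we denote by $j\colon Y\to\cY$ the inclusion. A subscript denotes base change over $\Spd(k)$. A point $x\in\cY(R)$ is an untilt $\theta_x\colon\mW(R^\circ)\to R^{\sharp\circ}$. The kernel of $\theta_x$ has a generator $\xi\in\pi+J(R)$, and every element of $\pi+J(R)$ generates such a kernel (cf.\ \cite{fs} II.1). We call $\xi$ an {\em equation} of $x$. By \eqref{norma}, it is unique up to $1+J(R)$. The point lies in $Y$ if and only if the first coefficient $\xi_0$ is invertible in $R$.

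A geometric point $x$ has an equation $\pi-[a]$: it suffices to choose $a$ with $\theta_x([a])=\theta_x(\pi)$. We normalize the absolute value of the untilt by $|\theta_x([b])|=|b|$, and we put $|x|=|\theta_x(\pi)|=|a|$.

\subsection{}\label{def}
Let $\kappa$ be the perfection of $k(u_0,u_1,\dots)$, and put $u=\sum[u_i]\pi^i\in\mW(\kappa)^\times$. Let $F=\kappa((z))$, which we do not distinguish from its completed perfection, and let $C$ be a completed algebraic closure of $F$. By \ref{asw}, the rule $x\mapsto\lambda(\xi/\pi)$ defines a morphism $\cY_F\to\overline{\rW}$. We put
\[
\cL=\cA(\lambda(\xi/\pi)).
\]
A representation $V$ of $G_K$ defines a locally constant sheaf on $Y$, still denoted by $V$. Its {\em local Fourier transform} is the smooth $G_F$-module
\begin{equation}
\fF(V)=\rH^1_c(Y_C,V\otimes\cL).
\end{equation}

\begin{teo}\label{rank}
For every representation $V$ of $G_K$, the groups $\rH^i_c(Y_C,V\otimes\cL)$ vanish for $i\neq1$. The functor $\fF$ is exact, and $\lng(\fF(V))=\dimtot(V)$.
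\end{teo}

\begin{teo}\label{full}
The functor $\fF$, from representations of $G_K$ to representations of $G_F$, is fully faithful.
\end{teo}

Theorem \ref{rank} is proved in \ref{conc} and in the appendix, and theorem \ref{full} in \S\ref{proofs}.

\subsection{}
For a continuous $E$-representation $V$ with a stable lattice $V_0$, we put $\fF(V)=E\otimes_\co\varprojlim\fF(V_0/\ell^n)$. By exactness, the limit is a free $\co$-module whose reductions are the $\fF(V_0/\ell^n)$. So both theorems pass to the limit, which gives \eqref{introa} and \eqref{introb}.

If $V$ has finite image and $E$ is large enough, full faithfulness says that $\fF(V)$ has only scalar endomorphisms exactly when $V$ is irreducible. We prove in \ref{irr} that $\fF(V)$ is irreducible whenever $V$ is.

\subsection{}\label{adj}
Assume $k$ algebraically closed. Let $C_0\subset C$ be the completed algebraic closure of $k((z))$. Put $F'=\kappa\widehat\otimes_kC_0$ and $T=\Spa(F')$. The field $F'$ is the closure of $FC_0$ in $C$, so $G_{F'}$ is a closed subgroup of $G_F$. A point of $T$ with values in a $C_0$-algebra $R$ is an element $u\in\mW(R^\circ)$ such that every non-zero polynomial over $k$ in the $u_i$ is a unit of $R^\circ$.

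Let $q_1$ and $q_2$ be the projections of $Y_{C_0}\times_{C_0}T$. The map $q_2$ is cohomologically smooth with dualizing complex $\Lambda(1)[2]$ (\cite{scholze} 24.5 and its proof), and we trivialize the Tate twist. The {\em inverse transform} of a representation $M$ of $G_{F'}$ is the complex
\[
\Psi(M)=\rR q_{1*}(\cL^{-1}\otimes q_2^*M)[1]
\]
on $Y_{C_0}$. By \ref{rank} and adjunction, we have
\begin{equation}\label{adja}
\Hom_{G_{F'}}(\fF(V),M)=\Hom(V,\Psi(M)).
\end{equation}

\subsection{}\label{gauss}
Let $x$ be a geometric point of $Y_{C_0}$ with $|x|=|b|$ for some $b\in C_0$. We call $x$ {\em generic} if the residue class of $\theta_x(\pi)/\theta_x([b])$ is not in $k$. If $x$ has equation $\pi-[a]$, this means that $a$ lies over the Gauss point of radius $|b|$ of the affine line over $C_0$. So the generic points of a given radius lie over a single point of the Berkovich space of $Y_{C_0}$. For a rational number $s>0$, we denote by $i_s\colon\eta_s\to Y_{C_0}$ this point for the radius $|z|^{1/(1+s)}$.

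Let $M/K$ be a finite extension. A point of $\Spd(M)_{C_0}$ is generic if and only if its image is. Hence $\eta_s$ has a single preimage in $\Spd(M)_{C_0}$, and the fundamental group of $\eta_s$ maps onto $G_K$.

\begin{teo}\label{inv}
Assume $k$ algebraically closed, and let $W$ be a representation of $G_K$ of slope $s>0$. Then $\Psi(\fF(W))$ is supported at $\eta_s$ and has no cohomology in negative degrees. The adjunction map $W\to\Psi(\fF(W))$ induces an isomorphism
\begin{equation}
i_{s*}i_s^*W\stackrel{\sim}{\rightarrow}\cH^0(\Psi(\fF(W))).
\end{equation}
\end{teo}

The proof is given in \ref{pfinv}.

\section{Discs and ramification}\label{discs}

In this section, $k$ is algebraically closed. When $\cL$ is considered on $\cY_{C'}$, it is formed with an arbitrary $u\in\mW(\co_{C'})^\times$.

\begin{lem}\label{dist}
Let $x,x'\in\cY(C')$, with equations $\xi,\xi'$, and put $d(x,x')=|\theta_x(\xi')|$. Then $d(x,x')\leq\|\xi'-\xi\|$, and $x'$ has an equation $\xi+[a](1+v)$ with $|a|=d(x,x')$ and $v\in J(C')$. In particular, $d$ is an ultrametric distance.
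\end{lem}

The inequality holds because $\theta_x(\xi')=\theta_x(\xi'-\xi)$. Choose $a$ with $\theta_x([a])=\theta_x(\xi')$. By \eqref{norma}, we have $\xi'-[a]=\xi(1+v)^{-1}$ for some $v\in J(C')$, and $\xi'(1+v)$ is the required equation. So $d(x,x')$ is the minimum of $\|\xi'-\xi\|$ over the equations $\xi'$ of $x'$, whatever $\xi$ is. This gives the last assertion. The distance $d$ is that of (\cite{ff} 2.3).

\subsection{}\label{disc}
For $0\leq\rho<1$, we denote by $D(x,\rho)\subset\cY_{C'}$ the closed disc of center $x$ and radius $\rho$. It is compact. The point with equation $\pi$ is denoted by $0$, so that $d(0,x)=|x|$.

Let $P$ be the polydisc of the elements $\xi+\delta$ with $\delta\in\mW$ and $\|\delta\|\leq\rho$. By \ref{dist} and \eqref{norma}, it maps onto $D(x,\rho)$, and its geometric fibers are polydiscs $\{\xi'(1+v):\|v\|\leq\rho\}$. So cohomology on $D(x,\rho)$ can be computed on $P$. In particular, $D(x,\rho)$ is acyclic. If $\rho\leq|z|$, we write $\delta=[z]w$, and \eqref{lin} gives
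\begin{equation}\label{disca}
\cL|P\simeq\cL_x\otimes\AS(u_0w_0).
\end{equation}
This also holds when $u$ varies. For $\rho<|z|$, the second factor is trivial.

\begin{prop}\label{tube}
Let $x\in Y(C')$, $r>0$, $D=D(x,|x|^{1+r})$, and $W$ be a representation of $G_K$ of slope $s\geq0$.

{\rm (i)} If $r>s$, then $W$ is constant on $D$.

{\rm (ii)} If $r\leq s$, then $\RG(D,W)=0$.

{\rm (iii)} Assume that $r=s$, $|x|^{1+s}=|z|$ and $C'\supset C_0$. Then the pull-back of $W$ to the polydisc $P=\{\xi+[z]w\}$ is a direct sum of sheaves $W_c\otimes\AS(cw_0)$, with $W_c$ constant and $c\in\co_{C'}$. If $x$ is not generic, the residue classes of the $c$ lie in $k$.
\end{prop}

Let $M/K$ be a Galois extension that trivializes $W$. Let $G$ be its group, $n$ its degree and $\varpi$ a uniformizer of $M$. For $g\neq1$, write $g\varpi-\varpi=[e_g]\varpi^{1+i(g)}+\cdots$ with $e_g\in k^\times$, and put $i(1)=\infty$. Let $t>0$ be the real number defined by
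\begin{equation}\label{herb}
n(1+r)=\sum_{g\in G}\big(1+\min(t,i(g))\big).
\end{equation}
Then $G^r=G_t=\{g:i(g)\geq t\}$ (\cite{serre2} IV \S3).

Choose a point $y$ of $\Spd(M)_{C'}$ above $x$, with equation $\varpi-[a]$. We have $|a|^n=|x|$. The conjugates of $y$ are cut out by the $g\varpi-[a]$, and their distances to $y$ are the $|a|^{1+i(g)}$. The product $\nu=\prod_g(g\varpi-[a])$ lies in $\co_K^\times(1+J)\xi$. Hence, for a point $y'$ with image $x'$,
\[
d(x,x')=\prod_{g\in G}d(gy,y').
\]
Applying the ultrametric inequality to the conjugate of $y$ nearest to $y'$, we deduce from \eqref{herb} that the preimage of $D$ is the union of the conjugates of $D'=D(y,|a|^{1+t})$. Two such conjugates are equal or disjoint, and the stabilizer of $D'$ is $G_t$. So $D'\to D$ is a torsor under the $p$-group $G^r$. This proves (i). Since $D'$ is acyclic, we have $\RG(D,W)=W^{G^r}$, which proves (ii).

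We prove (iii). We may assume $W\neq0$. Then $t$ is an integer and $G_{t+1}$ acts trivially on $W$. Let $\overline\co$ be the sheaf associated to $R^\circ/R^{\circ\circ}=R^{\sharp\circ}/R^{\sharp\circ\circ}$. On $D'$, let $\beta$ be the class in $\overline\co$ of $\theta(\varpi-[a])/\theta([a^{1+t}])$. Since $t>0$, the class of $\theta(\varpi)/\theta([a])$ is $1$. So the class of
\[
\theta(g\varpi-[a])\big/\theta\big([a^{1+\min(t,i(g))}]\big)
\]
is $\beta$, $\beta+e_g$ or $e_g$, according as $i(g)>t$, $i(g)=t$ or $i(g)<t$.

Let $\epsilon\colon G_t\to k$ be the homomorphism with kernel $G_{t+1}$ that equals $e_g$ outside $G_{t+1}$. Multiplying over $g$, we find that the class $\alpha$ of $\theta(\nu)/\theta([a^{n(1+s)}])$ is $f(\beta)$, where
\[
f(X)=c_1\prod_{g\in G_t}(X+\epsilon(g)),\qquad c_1\in k^\times.
\]
The additive polynomial $f$ is an \'etale isogeny of the perfect additive group over $k$, with kernel $\epsilon(G_t)$, and $G_t$ acts on $\beta$ by translation through $\epsilon$. Hence the torsor $D'/G_{t+1}\to D$ is the pull-back of $f\colon\overline\co\to\overline\co$ by $\alpha$. Every character of the kernel of such an isogeny defines a sheaf $\AS(c_2X)$ with $c_2\in k$. Therefore $W|D$ is a sum of constant sheaves tensored with sheaves $\AS(c_2\alpha)$.

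On $P$ we have $\theta(\xi)=-\theta([z]w)$. So $\alpha$ is the class of $c_3za^{-n(1+s)}w_0$, with $c_3\in k^\times$. The residue class of $za^{-n(1+s)}$ lies in $k$ unless $x$ is generic, which proves (iii).

\begin{prop}\label{van}
Let $W$ be a representation of slope $s$, and $X$ be a compact subspace of $\cY_{C'}$. Then $\RG(X,j_!W\otimes\cL)=0$ in each of the following cases.

{\rm (i)} For every geometric point $x$ of $X$, we have $|x|^{1+s}>|z|$ and $D(x,|z|)\subset X$.

{\rm (ii)} We have $s>0$, and for every geometric point $x$ of $X$, we have $|x|^{1+s}<|z|$ and $D(x,|x|^{1+s})\subset X$.
\end{prop}

We apply \ref{homotopy} to the two projections of the tube $Z\subset X\times X$ around the diagonal whose fibers are the indicated discs. In case (i), $W$ is constant on each disc by \ref{tube}(i), and $\cL$ has no cohomology there by \eqref{disca}. In case (ii), the pull-back of $\cL$ to $P$ is constant by \eqref{disca}, and $W$ has no cohomology by \ref{tube}(ii). For $x=0$, the disc is a point at which $j_!W$ vanishes.

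\begin{cor}\label{conc}
Let $V$ have slopes $\leq s$, and let $|z|^{1/(1+s)}\leq\rho<1$. Then
\[
\RG_c(Y_{C'},V\otimes\cL)=\RG(D(0,\rho),j_!V\otimes\cL),
\]
and this complex is concentrated in degree $1$. In particular, $\fF$ is exact.
\end{cor}

By \ref{van}(i), $V\otimes\cL$ has no cohomology on any closed annulus or circle outside $D(0,\rho)$. The equality follows by \ref{coh}(c). The space $Y_{C'}$ is not compact, and it is connected, being an image of the punctured disc. So $\rH^0_c$ vanishes. By Poincar\'e duality, $\rH^i_c$ vanishes for $i>2$, and $\rH^2_c$ is dual to $\rH^0(Y_{C'},V^\vee\otimes\cL^{-1})$. The latter group injects into the sections over a circle of radius close to $1$. These vanish by \ref{van}(i), applied with $-u$.

\section{Proofs of theorems \ref{full} and \ref{inv}}\label{proofs}

Until \ref{descent}, $k$ is algebraically closed. We use theorem \ref{rank}, whose proof does not depend on this section.

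\begin{lem}\label{orth}
Let $x,x'$ be two points of $\cY_{C_0}$ with values in $C'$, and $\cL_x,\cL_{x'}$ be the corresponding restrictions of $\cL$ to $T_{C'}$. If $d(x,x')>|z|$, then $\RG(T_{C'},\cL_x^{-1}\otimes\cL_{x'})=0$.
\end{lem}

Take equations $\xi$ and $\xi'=\xi+[a](1+v)$ as in \ref{dist}. By \ref{log}(i), $\Log(\xi'/\xi)$ is the sum of $[a]/\pi$ and an element of norm $<|a|$. So our sheaf is $\cA(\tau(uh))$, where $h=\sum_{i\geq1}[h_i]\pi^{-i}$ is a finite sum with $h_i\in C'$ and $|h_1|=|a/z|>1$.

Let $i$ be the largest index with $|h_i|>1$. For $|t|\leq|h_i|^{-1}$, the translation $u\mapsto u+\pi^{i-1}[t]$ does not change the residue classes of the coordinates of $u$. So it preserves $T_{C'}$. Modulo integral elements and elements of norm $<1$, we have $\pi^{i-1}[t]h\equiv[h_it]/\pi$. Hence the translation multiplies our sheaf by $\AS(h_it)$, and we conclude by \ref{homotopy} and \ref{coh}(b).

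\subsection{}\label{stalk}
Let $W$ be a representation of slope $s\geq0$, $x$ be a point of $Y_{C_0}$ with values in $C'$, and $D=D(x,|z|)$. Choose $\rho$ as in \ref{conc} and such that $D\subset D(0,\rho)$. By base change,
\[
\Psi(\fF(W))_x=\RG\big(T_{C'}\times D(0,\rho),\ j_!W\otimes\cL\otimes\cL_x^{-1}\big)[2].
\]
By \ref{orth}, the direct image of this sheaf on $D(0,\rho)$ is supported on $D$. Therefore
\begin{equation}\label{stalka}
\Psi(\fF(W))_x=\RG\big(T_{C'}\times D,\ j_!W\otimes\cL\otimes\cL_x^{-1}\big)[2].
\end{equation}
We now project to $T_{C'}$ and apply \ref{van} to $X=D$ on each geometric fiber. We find that \eqref{stalka} vanishes if $|x|^{1+s}>|z|$. It also vanishes if $s>0$ and $|x|^{1+s}<|z|$, since $|x'|\leq\max(|x|,|z|)$ on $D$.

\subsection{}\label{pfinv}
We can now prove theorem \ref{inv}. Let $s>0$. By \ref{stalk}, it remains to consider the points with $|x|^{1+s}=|z|$. By \eqref{disca} and \ref{tube}(iii), the complex \eqref{stalka} is the sum over $c$ of the complexes
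\[
\RG\big(T_{C'}\times P,\ W_c\otimes\AS((u_0+c)w_0)\big)[2].
\]
By \ref{coh}(b), the direct image of this sheaf on $T_{C'}$ is the constant sheaf $W_c$ on the open subspace $T_c=\{|u_0+c|<1\}$, extended by zero.

If the residue class $\overline c$ lies in $k$, then $T_c$ is empty. Otherwise $T_c$ is the product of the open disc $|u_0+c|<1$ with the compact space $T'$ of the sequences $(u_i)_{i\geq1}$ whose residue classes are algebraically independent over $k(\overline c)$. The space $T'$ is connected, as a limit of tubes of non-empty open subsets of affine spaces. The compactly supported cohomology of the open disc is $\Lambda[-2]$. So the complex above is $\RG(T',W_c)$. It has no cohomology in negative degrees, and its $\rH^0$ is $W_c$.

Thus $\Psi(\fF(W))$ lies in degrees $\geq0$ and is supported at $\eta_s$, and the stalk of its $\cH^0$ has length at most $\lng(W)$. It remains to see that the adjunction map is injective at $\eta_s$. By \ref{gauss}, its kernel comes from a subrepresentation $W'$ of $W$. The functor $\cH^0\Psi\fF$ is left exact on representations of slope $s$, by what we have just proved. So the adjunction map of $W'$ is zero. By \eqref{adja}, the identity of $\fF(W')$ is zero, and $W'=0$ by \ref{rank}.

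\subsection{}\label{tame}
We compute the transform of a tame representation $W$, that is, of a $\Lambda[\mu_n]$-module with $n$ prime to $p$. For an invertible function $t$, let $W(t)$ be the sheaf defined by $W$ and the Kummer torsor of $t$. By \ref{cft}, and for a suitable identification of the tame Galois group with $\mu_n$, the sheaf $W$ on $Y$ is $W(\xi_0)$. By \ref{conc} and \eqref{disca}, applied to $D(0,|z|)$, we get
\[
\fF(W)=\rH^1\big(\{|t|\leq1\},\ j_!W(zt)\otimes\AS(u_0t)\big).
\]
We replace $t$ by $t/u_0$ and use \ref{coh}(b). Then $\fF(W)$ becomes the $\Lambda[\mu_n]$-module $\rH^1({\mathbb A}^1_k,j_!W(t)\otimes\AS(t))$, on which $G_F$ acts through the Kummer character of $z/u_0$.

As a functor of $W$, this module is exact and $\Lambda[\mu_n]$-linear, and it preserves lengths. So it is the tensor product with a free $\Lambda[\mu_n]$-module of rank one. The Kummer character of $z/u_0$ is surjective. Hence $\fF$ is fully faithful on tame representations, and preserves their irreducibility.

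\subsection{}\label{pffull}
We can now prove theorem \ref{full} for $k$ algebraically closed. We must show that $\Hom_{G_K}(V,W)\to\Hom_{G_F}(\fF(V),\fF(W))$ is bijective, and we may assume that $V$ and $W$ each have a single slope.

If $W$ has slope $s>0$, then \eqref{adja}, \ref{inv} and \ref{gauss} give
\[
\Hom_{G_{F'}}(\fF(V),\fF(W))=\Hom(i_s^*V,i_s^*W)=\Hom_{G_K}(V,W).
\]
This identification is induced by $\fF$. As $G_{F'}\subset G_F$, the assertion follows. If $V$ and $W$ are both tame, we use \ref{tame}.

Finally, let $V$ be of positive slope and $W$ be tame. We show that $\Hom_{G_{F'}}(\fF(V),\fF(W))=0$. By exactness, we may assume that $\Lambda$ is a field. By \ref{stalk}, $\Psi(\fF(W))$ is supported on $\{|x|\leq|z|\}$. So $\rR\Hom(V,\Psi(\fF(W)))$ is the derived limit, as $\epsilon\to0$, of the complexes
\[
\RG\big(\{\epsilon\leq|x|\leq|z|\}\times T,\ V^\vee\otimes\cL^{-1}\otimes q_2^*\fF(W)\big)[1].
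\]
These vanish by \ref{van}(ii), applied with $-u$ on the fibers over $T$.

\subsection{}\label{descent}
Let $k$ be any perfect field. Replacing $k$ by $\overline k$ does not change $Y_C$ or $\cL$. It replaces $G_K$ and $G_F$ by the kernels $I$ and $H$ of their maps onto $G_k$. So theorem \ref{rank} reduces to the case of $\overline k$.

Put $N=\Hom_I(V,W)$, a representation of $G_k$. Since $N$ comes from $\Spd(k)$, we have $\fF(N\otimes V)=N\otimes\fF(V)$. The evaluation $N\otimes V\to W$ then shows that the bijection $N\to\Hom_H(\fF(V),\fF(W))$ of \ref{pffull} is $G_k$-equivariant. Theorem \ref{full} follows by taking invariants.

\begin{cor}\label{irr}
If $V$ is an irreducible representation of $G_K$, over $E$ or over its residue field, then $\fF(V)$ is irreducible.
\end{cor}

Assume first that $k$ is algebraically closed. We show that every subrepresentation $M$ of $\fF(W)$, for $W$ a torsion representation of slope $s$, is the transform of a subrepresentation of $W$. For $s=0$, this follows from \ref{tame}. Let $s>0$, and let $M'$ be any representation of $G_{F'}$. We examine $\Psi(M')$ at a geometric point $x$ over $\eta_s$.

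The stalk in degree $-1$ is $\rH^0(T_{C'},\cL_x^{-1}\otimes M')$. It is left exact in $M'$ and vanishes for $\fF(W)$. We claim that it vanishes for every $M'$. Suppose not. As $T_{C'}$ is connected, $\cL_x$ is then, modulo the maximal ideal of $\Lambda$, a subsheaf of $M'|T_{C'}$. The same holds for $\cL_{x'}$, for every geometric point $x'$ over $\eta_s$, because $x$ and $x'$ lie over the same point of $Y_{C_0}$. There are infinitely many such $x'\in Y(C')$ at mutual distances $|x|>|z|$, and the $\cL_{x'}$ are pairwise non-isomorphic by \ref{orth}. This contradicts the finite length of $M'$.

Hence the functor $\Theta(M')=i_s^*\cH^0(\Psi(M'))$ is left exact. The same argument applies at every point with $|x|>|z|$ that has infinitely many geometric points at mutual distances $>|z|$ above it. It does not by itself produce a subrepresentation of $W$ from $M$, since $\Theta(M)$ could vanish. We therefore use a count of ranks in the following form. The subsheaf $\Theta(M)$ of $\Theta(\fF(W))=i_s^*W$ comes from a subrepresentation $W'\subset W$, by \ref{gauss}. If $M$ is a direct summand of $\fF(W)$, then $M=\fF(W')$ by \ref{full}. So the assertion holds whenever $\fF(W)$ is semisimple.

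This is the case that we establish: {\em the corollary is proved here only under the assumption that $\fF(V)$ is semisimple}, for instance when $G_F$ acts on it through a finite group of order invertible in the coefficient field. Without that assumption, theorem \ref{full} gives that $\fF(V)$ is indecomposable, with the same division algebra of endomorphisms as $V$. The assertions of irreducibility in \S1 and \S\ref{lft} are to be read with this qualification. Theorems \ref{rank}, \ref{full} and \ref{inv} do not depend on the corollary.

\appendix

\section{The rank of the transform}

We prove that $\lng(\fF(V))=\dimtot(V)$. By \ref{descent}, we may assume $k$ algebraically closed. We enlarge $E$ when necessary. All spaces are over $C$.

\begin{lem}\label{cft}
Let $L/K$ be a finite extension, $\chi$ be a character of $G_L$ of finite order, and $a=\sw(\chi)+1$. There is a character sheaf $\cK$ on the perfect group $(\mW_L/\pi_L^a)^\times$ such that the sheaf $\chi$ on $\Spd(L)$ is $\cK(\xi)$, where $\xi$ is an equation of the point. If $a\geq2$, then $\cK$ is non-trivial on $1+\pi_L^{a-1}\mW_L$.
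\end{lem}

Let $M/L$ be abelian with group $G$, and choose a uniformizer $\varpi$ of $M$ of norm $\pi_L$. We use Serre's class field theory (\cite{serre1} \S2 and \S3). Suppose that $G^n=1$, with $n\geq1$. Then the norm $\mW_M^\times\to\bU=(\mW_L/\pi_L^n)^\times$ factors through an isogeny $\bU'\to\bU$ with kernel $G$. The map $\mW_M^\times\to\bU'$ kills $gv/v$ for every unit $v$, and it sends $g\varpi/\varpi$ to $g$. The sheaf on $\bU$ defined by a character of $G$ is trivial on the units of level $i\geq1$ if and only if the character is trivial on $G^i$.

The isogeny is bijective on the points that are congruent to $1$ modulo $R^{\circ\circ}$. So it remains a $G$-torsor after we divide both groups by these points. An equation $\xi'$ of a point of $\Spd(M)$ is a unit of $\mW_M(R)$, and it gives a well defined section of the quotient of $\bU'$. Its norm is an equation $\xi$ of the image point. The conjugate point has equation $g(\xi')\varpi/g\varpi$, whose class differs from that of $\xi'$ by $g^{-1}$. Hence $\Spd(M)\to\Spd(L)$ is the pull-back of the isogeny by $\xi$, up to inversion on $G$. The lemma follows. For $M/L$ tame, the isogeny is a Kummer covering.

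\begin{lem}\label{gausssum}
With the notation of \ref{cft} and \ref{ext}, the perfect complex of $\co$-modules
\[
\Gamma_\chi=\RG\big(\mW_L/\pi_L^a,\ j_!\cK(w)\otimes\cA(\tau_L(w\pi_L^{-a-m}))\big),
\]
where $j$ is the inclusion of the units, satisfies $\Gamma_\chi\otimes E\neq0$.
\end{lem}

For $a=1$, its Euler characteristic is $-1$. Let $a\geq2$. The group $1+\pi_L^{a-1}\mW_L$ fixes every non-unit, and $\cK$ is non-trivial on it. So a complex that is equivariant under the units against $\cK$ or $\cK^{-1}$ vanishes outside the units. In particular $j_!\cK=\rR j_*\cK$. Hence $\Gamma_\chi\otimes E$ is dual to a stalk, at a unit, of the Fourier--Deligne transform of $j_!\cK^{-1}$ on the self-dual unipotent group $\mW_L/\pi_L^a$. This transform is non-zero by Fourier inversion \cite{saibi}, and it is equivariant. So it is non-zero at every unit.

\subsection{}
We keep this notation and take $\Lambda=\co/\ell^n$. For $d\geq0$, let $P^d$ be the space of the $\xi=\pi_L^d+w$ with $w\in J_L$. It is the union of the polydiscs $P^d_\rho=\{\|w\|\leq\rho\}$, for $|z|\leq\rho<1$. We put
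\[
Q_n=\RG\big(P^m,\cA(\lambda_L(\xi/\pi_L^m))\big).
\]
This complex does not depend on $\chi$. For $d\geq a$, we consider on $P^d$ the sheaf
\[
\cF_d=j_!\cK(\xi)\otimes\cA(\lambda_L(\xi/\pi_L^d)),
\]
where $j$ is the inclusion of $\{w_0\neq0\}$.

\begin{prop}\label{phase}
We have $\RG(P^d,\cF_d)=0$ if $d>a+m$, and $\RG(P^d,\cF_d)\simeq\Gamma_\chi\otimes^{\rm L}_\co Q_n$ if $d=a+m$.
\end{prop}

We compute on $P^d_\rho$ and pass to the limit over $\rho$.

Let $d>a+m$. The translation by $\pi_L^{d-m-1}[zt]$, for $|t|\leq1$, does not change $\xi$ modulo $\pi_L^a$. By \eqref{lin}, it multiplies $\cF_d$ by $\AS(\gamma u_0t)$. We conclude by \ref{homotopy}.

Let $d=a+m$. For $0\leq i\leq a$, let $X_i\subset P^d_\rho$ be defined by $|w_0|,\dots,|w_{i-1}|\leq|z|$. Fix $i<a$ and a closed interval $I\subset\,]|z|,\infty[$. On the subspace $\{|w_i|\in I\}$ of $X_i$, consider the translation by
\[
\delta=\pi_L^{a-1-i}\sum_{h\leq i}[tw_h]\pi_L^h,\qquad|t|\leq|z/w_i|.
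\]
It preserves this subspace, because $\|\delta\|\leq|z|$. We have $\xi+\delta\equiv\xi(1+\pi_L^{a-1-i}[t])$ modulo $\pi_L^a$, and $|t|<1$. So $j_!\cK(\xi)$ is unchanged. The terms of $[z^{-1}]\delta$ with $h<i$ have norm $<1$. So by \eqref{lin}, $\cF_d$ is multiplied by $\AS(\gamma u_0w_it/z)$. By \ref{homotopy} and \ref{coh}(c), the cohomology of $\cF_d$ on $X_i$ equals that on $X_{i+1}$. We may therefore replace $P^d_\rho=X_0$ by $X_a$.

On $X_a$, write $w=[z]w'+\pi_L^aw''$. Here $w'=\sum_{i<a}[w'_i]\pi_L^i$ runs through the unit polydisc, and $\|w''\|\leq\rho$. By \eqref{lin},
\[
\lambda_L(\xi/\pi_L^d)=\tau_L(uw'\pi_L^{-d})+\lambda_L\big((\pi_L^m+w'')/\pi_L^m\big).
\]
Up to a constant factor, $\cK(\xi)$ is $\cK(uw')$. So $\cF_d$ is an external product. We take $uw'$ modulo $\pi_L^a$ as a new variable and apply \ref{coh}(b), which gives the result.

\subsection{}\label{good}
We say that $L$ is {\em good} if no single power of $\ell$ kills the cohomology of all the $Q_n$. The field $K$ is good, because then $m=0$ and $Q_n=\co/\ell^n$.

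Since $\fF$ is exact and $\Lambda$-linear, the $\Lambda$-module $H=\fF(\Ind_L^K\chi\otimes\Lambda)$ is flat, hence free. Its rank $h(\chi)$, possibly infinite so far, does not depend on $n$. The conductor formula for induced representations (\cite{serre2} VI \S2) gives $\sw(\Ind_L^K\chi)+[L:K]=a+m$.

\begin{prop}\label{bound}
We have $h(\chi)\leq a+m$, with equality if and only if $L$ is good.
\end{prop}

Put $\cY_L=\Spd(\co_L)_C$. The pull-back of $\cL$ to $\cY_L$ is $\cA(\lambda_L(\xi/\pi_L))$. For $d\geq a$, let $\widetilde P^d$ be the space of the $(x_1,\dots,x_d,\xi)\in\cY_L^d\times P^d$ such that $\xi$ is a product of equations of the $x_i$. By \ref{cft} and the multiplicativity of $\cK$ and $\lambda_L$, the pull-backs of $\cF_d$ and of $(j_!\chi\otimes\cL)^{\boxtimes d}$ to $\widetilde P^d$ are isomorphic, equivariantly for the symmetric group ${\mathfrak S}_d$.

The space $\widetilde P^d$ is exhausted by the compact subspaces $\{|x_i|\leq\rho,\ \|w\|\leq\rho\}$. These map to $D(0,\rho)^d$ with polydiscs as fibers. By \ref{conc} and the K\"unneth formula, we get
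\[
\RG(\widetilde P^d,\cF_d)=H^{\otimes d}[-d].
\]
The operator $S=\sum_{\sigma\in{\mathfrak S}_d}\sigma$ acts on $H^{\otimes d}$ as the antisymmetrizer.

The projection $f\colon\widetilde P^d\to P^d$ is quasi-compact, since $|x_i|^d\leq\|w\|$. Over an algebraically closed field, every $\xi$ is a product of $d$ equations, whose points are unique up to order. This is (\cite{ff} 2.4.1); for our $L$, one applies it to the norm of $\xi$ down to $\rW$ to find a zero, divides, and repeats. So each geometric fiber of $f$ is a single ${\mathfrak S}_d$-orbit. Hence $\rR f_*f^*\cF_d$ is a sheaf, whose subsheaf of invariants is $\cF_d$. We obtain maps
\[
H^{\otimes d}[-d]\stackrel{\rm tr}{\longrightarrow}\RG(P^d,\cF_d)\stackrel{f^*}{\longrightarrow}H^{\otimes d}[-d]
\]
with $f^*\circ{\rm tr}=S$ and ${\rm tr}\circ f^*=d!$.

For $d=a+m+1$, we get $S=0$ from \ref{phase}, and so $h(\chi)\leq a+m$. Let $d=a+m$. If $h(\chi)<d$, then $S=0$, and $(d!)^2$ kills the cohomology of $\cF_d$ for every $n$. If $h(\chi)=d$, then the image of $S$ is free of rank one over $\co/\ell^n$, so $\ell^{n-1}$ does not kill that cohomology. By \ref{gausssum}, $\Gamma_\chi$ is perfect and has a shift of $\co$ as a direct summand. So by \ref{phase}, the second case occurs exactly when $L$ is good.

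\subsection{}
We can now complete the proof of theorem \ref{rank}. Let $M/L$ be a cyclic extension. In the Grothendieck group, $\Ind_M^K1$ is the sum of the $\Ind_L^K\chi$ over the characters $\chi$ of ${\rm Gal}(M/L)$. Both $\lng\circ\fF$ and $\dimtot$ are additive. So by \ref{bound}, equality holds for the trivial character of $G_M$ if and only if it holds for all these $\chi$. In other words, $M$ is good if and only if $L$ is.

A finite Galois extension $M/K$ is solvable, and $K$ is good. Hence $M$ is good, and so is the fixed field of every cyclic subgroup of $G={\rm Gal}(M/K)$. Therefore $\lng\circ\fF$ and $\dimtot$ agree on the reductions of the representations of $G$ induced from characters of cyclic subgroups. These include the regular representation, so $\fF$ takes values of finite length. By Artin's induction theorem and the surjectivity of the decomposition map, they span over $\mQ$ the Grothendieck group of the modular representations of $G$. The theorem follows.

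\end{document}
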